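# K-PROCESSES, PURE STATES AND SCALING LIMIT FOR THE LANGEVIN DYNAMICS OF THE SPHERICAL $p$-SPIN GLASS

Claude

*Autonomous unpublished manuscript*

We consider the Langevin dynamics of the spherical pure $p$-spin glass below the critical temperature, with $p$ large but fixed. We prove that on the time scale of equilibration it is asymptotically a K-process on its pure states. The stationary masses are Poisson–Dirichlet, and the uniform measure on the sphere plays the role of the unstable state.

**1. Introduction.** The trap model of Bouchaud and Dean [8] rests on a renewal hypothesis: a glassy system that leaves a deep state forgets where it was, and starts afresh. Fontes and Mathieu [16] found the infinite-volume form of this model. It is the K-process, a Markov process which passes, after each of its stable states, through a single unstable state $\infty$. They proposed it as a prototype for the low-temperature dynamics of mean-field spin glasses, and expected variants of it to appear in other models. In this paper we derive such a variant from the usual dynamics of a spin glass with correlated energies.

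K-processes have since been obtained for the random hopping dynamics of the Random Energy Model (REM) [15], whose extreme time scales were first studied in [5]. They also arise from trap models on general graphs [21], on trees [13] and in a Gaussian free field [11]. Versions with a nonuniform entrance law appear in [7, 17, 21]. In all these works the routes between traps are prescribed in advance. The same is true of the aging result for the $p$-spin model in [4]. For the Metropolis dynamics of the REM, aging before equilibration is proved in [10, 18], using the independence of the energies.

For the Langevin dynamics of the spherical $p$-spin model, the evolution is known on time scales that do not grow with the volume [6, 12], and the spectral gap is exponentially small at low temperature [19]. The motion between deep states takes exponentially long times. It depends on the barriers and connections of the whole landscape, and whether it fits the trap picture is a standing question in the physics literature [24, 25]. To our knowledge, no limit theorem for the motion among the pure states was available.

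Our result holds at inverse temperature $\kappa\sqrt{\log p}$, for any $\kappa>1$ and all $p\ge p_0(\kappa)$. The critical inverse temperature is asymptotic to $\sqrt{\log p}$, so every fixed fraction of the critical temperature is covered. To the $j$th pure state we attach its Gibbs mass $\gamma_j$ and a time $T_j$, defined through a capacity. The diffusion then behaves as follows (Theorem 4.1). It stays in state $j$ for an exponential time of mean $\gamma_jT_j$. It then chooses the next state with probabilities proportional to $1/T_i$, *whatever $j$ was*. A quench from infinite temperature chooses its first state by the same rule. Thus the renewal hypothesis becomes exact at this time scale.

We also show that the masses converge to a Poisson–Dirichlet law and that the total entrance rate is infinite (Theorem 4.2). We do not compute the $T_j$ beyond exponential order, and we do not decide whether their ratios are tight. For this reason the approximation by a K-process holds along the full sequence of volumes, while convergence to a fixed K-process is stated along subsequences (Corollary 4.3).

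The main difficulty is that the optimal escape routes from a well are unknown. We never locate them. Instead we show that the currents leaving two different wells are asymptotically orthogonal (Proposition 6.3). By the Kac–Rice formula, one of the wells may be regarded as inserted at a uniformly random place in an independent landscape. At overlap $q$ with this place, the insertion changes the energy by at most a constant times $N|q|^{p-1}$. A given current has only a fraction $e^{-Nq^2/2}$ of its energy there on average, so it hardly notices the new well.

The static input comes from Auffinger, Ben Arous and Černý [1] and from Subag and Zeitouni [27]. Subag [26] described the pure states at sufficiently low temperature, and Section 5 adapts his method to our range. The use of capacities follows the potential-theoretic approach to metastability [9], and resolvents are used in the spirit of [22]. Lemma 6.2 is a continuous form of the good-path arguments of [10, 14].

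Section 2 introduces the K-processes we need, and Section 3 gives a criterion for a diffusion to be close to one. The main results are stated in Section 4. Sections 5 and 6 treat the wells and their capacities, and Section 7 completes the proofs.

## 2. K-processes with weights.

2.1. *Construction.* Let $I=\{1,\dots,M\}$, and let $\gamma_j,T_j$, $j\in I$, be positive numbers with $\sum\gamma_j\le1$. For $a:I\to\mathbb R$ put

$$a_\infty=\frac{\sum_j a_j/T_j}{\sum_j1/T_j},\qquad \mathcal D^K(a)=\sum_j\frac{(a_j-a_\infty)^2}{T_j}.$$

Let $Y$ be the Markov chain with Dirichlet form $\mathcal D^K$ on $\ell^2(\gamma)$, and $P_t^K$ its semigroup. It stays at $j$ for an exponential time of mean $\gamma_jT_j$, and then moves to an extra state $\infty$. It leaves $\infty$ at once, entering $I$ with probabilities proportional to $1/T_j$. Thus $E_\infty a(Y_t)=(P^K_ta)_\infty$.

2.2. *The Green function.* Fix $T>0$ and set

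$$R^K=\int_0^\infty e^{-s}P^K_{Ts}\,ds,\qquad \omega_j=\frac T{T_j},\qquad h_j=\frac{\gamma_j\omega_j}{\gamma_j+\omega_j}.$$

If $b=R^Ka$, then $(b,b_\infty)$ minimizes

$$J(b,c)=\sum_j\big[\gamma_j(b_j^2-2a_jb_j)+\omega_j(b_j-c)^2\big].\tag{2.1}$$

Solving this quadratic problem gives

$$b_j=\frac{\gamma_ja_j+\omega_jb_\infty}{\gamma_j+\omega_j},\qquad b_\infty=\frac{\sum h_ja_j}{\sum h_j},\qquad \min J=\min_c\sum_j\big[h_j(a_j-c)^2-\gamma_ja_j^2\big].\tag{2.2}$$

Moreover $P^K_{Tt}=\Phi_t(R^K)$, where $\Phi_t(r)=e^{t(1-1/r)}$ and $\Phi_t(0)=0$.

2.3. *Infinite volume.* The formulas for $b$ in (2.2) make sense for a positive probability vector $(\gamma_j)_{j\ge1}$ and any $\omega\in[0,\infty]^{\mathbb N}$ with $\omega_1=1$. When $\omega_j=\infty$ they read $b_j=b_\infty$.

LEMMA 2.1. *Suppose the parameters of a sequence of finite chains converge to such a pair, $\gamma$ in $\ell^1$ and $\omega$ coordinatewise. Then the finite-dimensional distributions of $(Y_{Tt})_{t>0}$, started from $\infty$, converge to a limit depending only on $(\gamma,\omega)$.*

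PROOF. Put $v_j=h_j/\sqrt{\gamma_j}\le\sqrt{\gamma_j}$. In the coordinates $\sqrt{\gamma_j}a_j$, the operator $R^K$ is the diagonal operator with entries $\gamma_j/(\gamma_j+\omega_j)$ plus $v\otimes v/\sum h_j$. The functional $a\mapsto(R^Ka)_\infty$ is the scalar product with $v/\sum h_j$. By dominated convergence, $v$ converges in $\ell^2$ and $R^K$ converges strongly. Since $\Phi_t(r)$ and $\Phi_t(r)/r$ are continuous on $[0,1]$, both $P^K_{Tt}$ and the functional $a\mapsto(P^K_{Tt}a)_\infty$ converge. The claim follows from the Markov property. $\square$

We call the limit the K$(\gamma,\omega)$-*process*.

REMARK 2.2. For $\omega\equiv1$, (2.2) gives the Green function of the K-process of [16] with $c=0$. Finite positive weights give the processes of [17, 21]. States with $\omega_j=\infty$ merge with $\infty$, and their total mass takes the place of the parameter $c$ of [16].

**3. A comparison result.** Let $X$ be a reversible diffusion on a compact manifold, with invariant probability $\pi$, semigroup $P_t$ and Dirichlet form $\mathcal D$. Let $\nu$ be a probability measure equivalent to $\pi$, and let $B_j$, $j\in I$, be disjoint sets. Write

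$$\gamma_j=\pi(B_j),\qquad \pi_j=\pi(\cdot\mid B_j),\qquad \bar f_j=\pi_j(f),\qquad f_j=\nu(f\mid B_j).$$

Let $Y$ be the chain of Section 2.1 with these masses and some times $T_j$. All these objects depend on a parameter $N$. We assume that, for some $k\le M$, $T_0>0$ and $\eta\to0$, the following hold.

(A1) $\gamma_1+\dots+\gamma_k\ge1-\eta$.

(A2) $\sum_{j\le k}\int_{B_j}(f-f_j)^2d\pi\le\eta T_0\mathcal D(f)$ for all $f$.

(A3) If $|f|\le1$, then $\sum_{j\le k}(f_j-\nu(f))^2/T_j\le(1+\eta)\mathcal D(f)+\eta/\max_{j\le k}T_j$.

(A4) For each $b\in\mathbb R^k$ there is $f$ with $f_j=b_j$ for $j\le k$ and $\mathcal D(f)\le(1+\eta)\sum_{j\le k}b_j^2/T_j$.

THEOREM 3.1. *Fix $m\ge1$ and $\varepsilon\in(0,1)$, and let $i\le k$ satisfy $\gamma_i\ge\varepsilon$. Uniformly over functions $|f^l|\le1$ and times with $t_1\ge T_0$ and $t_{l+1}-t_l\ge T_0$,*

$$E_{\pi_i}\prod_{l=1}^mf^l(X_{t_l})-E_i\prod_{l=1}^m\bar f^{\,l}(Y_{t_l})\to0.$$

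*If also $t_1\ge\varepsilon T_i$, the same holds with $X$ started from $\nu$ and $Y$ from $\infty$.*

PROOF. We identify $a:I\to\mathbb R$ with the function equal to $a_j$ on $B_j$ and to zero elsewhere. Norms are those of $L^2(\pi)$.

*Resolvents.* Fix $T\ge T_0$ and $|f|\le1$, and let $R=\int_0^\infty e^{-s}P_{Ts}ds$. The function $u=Rf$ minimizes

$$\mathcal J(g)=\pi(g^2-2fg)+T\mathcal D(g),$$

and it satisfies $|u|\le1$ and $T\mathcal D(u)\le1$. Similarly $b=R^K\bar f$ satisfies $|b|\le1$ and $T\mathcal D^K(b)\le1$.

Let $\hat J$ be (2.1) with $a=\bar f$, restricted to $j\le k$, and with $\omega_j$ replaced by $\hat\omega_j=\min(\omega_j,\eta^{-1/2})$. We claim that

$$\hat J\big((u_j),\nu(u)\big)\le\mathcal J(u)+o(1)\le J(b,b_\infty)+o(1)\le\min\hat J+o(1).$$

The first inequality follows from (A1), (A2), and (A3) multiplied by $\min(T,\eta^{-1/2}\max_{j\le k}T_j)$. For the second, apply (A4) to the values $b_j-b_\infty$, add $b_\infty$, and truncate the result to $[-1,1]$. By (A1) and (A2) this function is within $o(1)$ of $b$ in norm, and we use it as a competitor for $\mathcal J$. The third follows from (A1) and (2.2), since replacing $\omega_j$ by $\hat\omega_j$ changes $h_j$ by at most $\gamma_j\eta^{1/2}$.

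Also $\hat J(b,b_\infty)\le J(b,b_\infty)+o(1)$. Thus both points minimize the quadratic function $\hat J$ up to $o(1)$, and their difference $(d,d_\infty)$ satisfies

$$\sum_{j\le k}\big[\gamma_jd_j^2+\hat\omega_j(d_j-d_\infty)^2\big]=o(1).$$

When $T\ge\varepsilon T_i$, the $i$th term is at least $\varepsilon d_\infty^2/2$. Hence

$$\|Rf-R^K\bar f\|=o(1),\qquad \nu(Rf)-(R^K\bar f)_\infty=o(1).\tag{3.1}$$

Here and below, statements involving $\nu$ or $\infty$ require $T\ge\varepsilon T_i$. The same bound on the $i$th term, together with (A2) and (A3), gives

$$|a_\infty|\le C_\varepsilon\big(\|a\|^2+T\mathcal D^K(a)\big)^{1/2},\qquad |\nu(g)|\le C_\varepsilon\big(\|g\|^2+T\mathcal D(g)\big)^{1/2}+o(1)\tag{3.2}$$

for all $a$ and all uniformly bounded $g$. In particular $|(R^Ka)_\infty|$ and $|(P^K_Ta)_\infty|$ are at most $C_\varepsilon\|a\|$.

*Semigroups.* By iteration, (3.1) holds for each power of the resolvents. Given $\theta>0$, choose a polynomial $\Psi$ with $|\Phi_1(r)-\Psi(r)|\le\theta r$ on $[0,1]$. The function $g=(P_T-\Psi(R))f$ is uniformly bounded, and

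$$\|g\|^2+T\mathcal D(g)=\pi(g\,R^{-1}g)\le\theta^2.$$

The same is true for $Y$. By (3.2), and since $\theta$ is arbitrary, (3.1) holds with $P_T,P^K_T$ in place of $R,R^K$, uniformly in $T$.

Finally put $G^m=f^m$ and $G^l=f^lP_{t_{l+1}-t_l}G^{l+1}$. By backward induction, $\bar G^l$ is within $o(1)$ in norm of the corresponding function for $Y$. One more application of the semigroup estimate, with $T=t_1$, proves both assertions. $\square$

**4. A scaling limit for the spherical $p$-spin model.** Let $S$ be the unit sphere of $\mathbb R^N$ and $\nu$ its uniform probability. Let $H$ be the centered Gaussian field with

$$\mathbb E\,H(\sigma)H(\sigma')=N(\sigma\cdot\sigma')^p.$$

The energy is $-H$. For even $p$ we identify $\sigma$ with $-\sigma$, so that all sets and functions are even. Fix $\kappa>1$ and put

$$\beta=\kappa\sqrt{\log p},\qquad Z=\nu(e^{\beta H}),\qquad \pi=Z^{-1}e^{\beta H}\nu,\qquad \mathcal E(f)=\int|\nabla f|^2e^{\beta H}d\nu.$$

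The Langevin dynamics $X$ has generator $\Delta+\beta\nabla H\cdot\nabla$ and Dirichlet form $\mathcal D=\mathcal E/Z$. The other common normalization differs by a factor $N$ in time. Expectations for $X$ and $Y$ are taken with $H$ fixed.

Let $E_0$ be the limit of $N^{-1}\max H$, and let $\mathcal N$ be the set of critical points $x$ with $H(x)\ge NE_0-N^{0.92}$. The *pure states* are the caps

$$B_x=\{\sigma:\ \sigma\cdot x>0,\ p(1-(\sigma\cdot x)^2)\le z_*\},\qquad x\in\mathcal N.$$

Here $z_*$ is a constant multiple of $1/\log p$, fixed in Section 5. These caps are disjoint with probability tending to one. We label them $B_1,\dots,B_M$ in decreasing order of $\gamma_j=\pi(B_j)$.

Let $\delta=1/(200\kappa^2)$ and $\lambda=p^{-(1/2-\delta)N}$, and define

$$Q(f)=\mathcal E(f)+\lambda\nu(f^2),\qquad w_j=\min\{Q(f):\nu(f\mid B_j)=1\},\qquad T_j=Z/w_j.\tag{4.1}$$

The term $\lambda\nu(f^2)$ grounds the bulk of the sphere, so $w_j$ is the capacity between $B_j$ and the bulk. Let $Y$ be the chain of Section 2.1 with parameters $(\gamma_j,T_j)$.

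THEOREM 4.1. *For every $\kappa>1$ there is $p_0$ such that the following holds for $p\ge p_0$. Fix $i,m\ge1$ and $\varepsilon>0$. As $N\to\infty$,*

$$\sup\left|E_\nu\prod_{l=1}^mf^l(X_{t_l})-E_\infty\prod_{l=1}^m\bar f^{\,l}(Y_{t_l})\right|\to0\quad\text{in probability.}$$

*The supremum is over all measurable $f^l:S\to[-1,1]$ and all times with $t_1\ge\varepsilon T_i$ and $t_{l+1}-t_l\ge p^{N/2}$. The same holds with $X$ started from $\pi_i$ and $Y$ from $i$, and then $t_1\ge p^{N/2}$ suffices.*

THEOREM 4.2. *For $\kappa>1$ and $p\ge p_0$:*

(a) *$(\gamma_j)$ converges in law in $\ell^1$ to the Poisson–Dirichlet distribution $PD(\alpha,0)$. Here $\alpha\in(0,1)$, and $\alpha\to1/\kappa$ as $p\to\infty$.*

(b) *For each $i$, $\sum_{j\le k}T_i/T_j\to\infty$ in probability, as $N\to\infty$ and then $k\to\infty$.*

(c) *There are deterministic $t_N$ such that $N^{-1}\max_j|\log(T_j/t_N)|\to0$ in probability. For large $N$, $p^{(\kappa-\varepsilon_p)N}\le t_N\le p^{(\kappa+\varepsilon_p)N}$, where $\varepsilon_p\to0$ as $p\to\infty$.*

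COROLLARY 4.3. *Every sequence of values of $N$ has a subsequence along which $(\gamma_j,T_1/T_j)_j$ converges in law to some $(\gamma,\omega)$. Start $X$ from $\nu$. Along this subsequence, the finite-dimensional distributions of the label of the pure state containing $X_{T_1t}$, $t>0$, converge in law to those of the K$(\gamma,\omega)$-process started from $\infty$. The vector $\gamma$ has law $PD(\alpha,0)$, and $\sum_j\omega_j=\infty$ almost surely.*

PROOF. Use Theorem 4.2(a) and the compactness of $[0,\infty]^{\mathbb N}$ to extract the subsequence. Then apply Theorem 4.1 with $i=1$, Lemma 2.1, and Theorem 4.2(b). $\square$

REMARK 4.4. The time $T_j$ has a meaning independent of the device (4.1). Observe $X$, started from $\nu$, at an independent exponential time of mean $T\ge\varepsilon T_j$. By Theorem 4.1 and (2.2), it lies in $B_j$ with probability

$$\frac{h_j}{\sum_ih_i}+o(1),\qquad h_i=\frac{\gamma_i}{1+\gamma_iT_i/T}.$$

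For $T=T_j/\varepsilon$ the ratio is at least $\gamma_j/(1+\varepsilon)$. For $T=\varepsilon T_j$ it is at most $2\max\{\varepsilon/\gamma_k,\,1/\sum_{i\le k}T_j/T_i\}$ for every $k$. By Theorem 4.2 this is small when $k$ is large and $\varepsilon$ is then small. So $T_j$ is the time scale on which a quench populates the $j$th pure state.

REMARK 4.5. We do not exclude that some $\omega_j$ in Corollary 4.3 equal $0$ or $\infty$. In that case the pure states would be reached on separated time scales. Theorem 4.1 covers all these scales at once.

**5. The deep wells.** Write $\ell=\log p$. Constants $C,c$ depend only on $\kappa$, while $C_p,c_p$ may also depend on $p$. The symbol $o_p(1)$ denotes a quantity tending to zero as $p\to\infty$. All statements are for $p$ large and then $N$ large, and "w.h.p." means with probability tending to one as $N\to\infty$.

We use three large constants $A$, $K_0$ and $L$. They are chosen in this order and depend only on $\kappa$. We set $z_*=(5A+8)/\ell$.

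5.1. *Conditioning on a critical point.* Given $x\in S$, write $\sigma=qx+s\tau$, where $s=\sqrt{1-q^2}$ and $\tau$ is a unit vector orthogonal to $x$. Put

$$\zeta=\zeta_x(\sigma)=ps^2,\qquad C_x(z)=\{q>0,\ \zeta\le z\}.$$

Thus $B_x=C_x(z_*)$. The function $\sqrt{\zeta_x(\sigma)}$ obeys the triangle inequality. Under $\nu$ the variables $\zeta$ and $\tau$ are independent, and $\zeta$ has density proportional to $\zeta^{(N-3)/2}(1-\zeta/p)^{-1/2}$. In particular $\nu(C_x(z))=(z/p)^{N/2}e^{O(\log N)}$.

Expanding the covariance gives, as in [26],

$$H(\sigma)=H(x)q^p+q^{p-1}\sigma\cdot\nabla H(x)+W_x(\sigma),\qquad W_x=\sum_{k=2}^pa_kH_k(\tau),$$

where $a_k=\binom pk^{1/2}q^{p-k}s^k$ and $H_k$ has covariance $N(\tau\cdot\tau')^k$. The variables $H(x)$, $\nabla H(x)$ and the fields $H_k$ are independent. The coordinates of $\nabla H(x)$ have variance $Np$. Hence the law of $H$ given $H(x)=Nu$ and $\nabla H(x)=0$ is that of

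$$H^{x,u}=Nuq^p+W_x=H+D,\qquad D=(Nu-H(x))q^p-q^{p-1}\sigma\cdot\nabla H(x).\tag{5.1}$$

Let $\Omega(t)$ be the integral of $\log|t-y|$ against the semicircle law on $[-2,2]$, and let

$$\Theta(u)=\tfrac12\big(1+\log(p-1)\big)-\tfrac12u^2+\Omega\big(u\sqrt{p/(p-1)}\big).$$

By [1], $E_0$ is the largest zero of $\Theta$. For $t\ge3$ we have $\Omega(t)=\log t+O(1)$ and $0<\Omega'(t)\le1$. Therefore

$$E_0^2=\ell+\log\ell+O(1),\qquad \Theta(u)\le E_0(E_0-u)_+\quad\text{for }u\ge E_0/2.\tag{5.2}$$

Corollary 2 of [27] states that $\max H-NE_0+c_p\log N$ is tight, for a certain $c_p>0$. So w.h.p.

$$NE_0-\sqrt N\le\max H\le NE_0.\tag{5.3}$$

By Gaussian concentration, $\mathbb P(\max H>N(E_0+1))\le e^{-cN}$.

LEMMA 5.1. *Let $0\le F\le e^{C_pN}$ be measurable, and let $x$ be uniform on $S$ and independent of $H$. Then, with the sum over critical points $y$ such that $E_0/2\le H(y)/N\le E_0+1$,*

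$$\mathbb E\sum_yF(y,H)\le e^{N^{0.8}}\int_{E_0/2}^{E_0+1}e^{N\Theta(u)}\,\mathbb EF(x,H^{x,u})\,du+e^{-N^{1.5}}.$$

PROOF. By the Kac–Rice formula [2] and the computation of the Hessian in [1], the left-hand side equals

$$e^{O(\log N)}(e(p-1))^{N/2}\int e^{-Nu^2/2}\,\mathbb E\big[|\det(\mathbf G-t)|\,F(x,H^{x,u})\big]du.$$

Here $t=u\sqrt{p/(p-1)}\ge3$, and $\mathbf G$ is a GOE matrix of dimension $N-1$ with off-diagonal variance $1/N$.

We have $\log|\det(\mathbf G-t)|\le V:=\operatorname{tr}\log\max(|\mathbf G-t|,1)$. The variable $V$ is a $\sqrt2$-Lipschitz function of the underlying standard Gaussians. The mean spectral distribution is within $O(N^{-1/4})$ of the semicircle law in Kolmogorov distance [3]. With the Gaussian tail of $\|\mathbf G\|$, this gives $\mathbb EV\le N\Omega(t)+C_pN^{3/4}$. By concentration, the event $V>N\Omega(t)+N^{0.8}/2$ contributes at most $e^{-cN^{1.6}}$. $\square$

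5.2. *Shape and mass of the wells.* Call $x$ *regular* if:

- $\sup|H_k|\le K_0kN$ for all $2\le k\le p$;
- for at least half of the directions $\tau$, $W_x\ge-K_0N$ on the quarter circle from $x$ to $\tau$.

This is a property of $W_x$ alone. The Sudakov–Fernique inequality gives $\mathbb E\sup H_k\le\sqrt kN$, and the expected supremum of $|W_x|$ on a circle is at most $C_p\sqrt N$. By Gaussian concentration and Markov's inequality, a given $x$ fails to be regular with probability at most $e^{-K_0^2N/4}$.

LEMMA 5.2. *Let $x$ be a regular critical point with $E_0-1\le H(x)/N\le E_0$. Then, uniformly on $C_x(2L)$,*

$$H=(1+o_p(1))N\sqrt\ell\,e^{-\zeta/2},\qquad \partial_\zeta H=-\tfrac12(1+o_p(1))N\sqrt\ell\,e^{-\zeta/2}.$$

PROOF. On this cap $|\partial_\zeta a_k|\le(1+k/(2\zeta))\zeta^{k/2}/\sqrt{k!}$. As $k\ge2$, this gives $|\partial_\zeta W_x|\le CN$ and $|W_x|\le CN$. Now use $H=H(x)q^p+W_x$, $q^p=(1-\zeta/p)^{p/2}$ and (5.2). $\square$

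In particular $C_x(2L)$ contains no other critical point, and

$$-N\sqrt\ell\le\partial_\zeta H\le-N\sqrt\ell/4\quad\text{on }C_x(1).\tag{5.4}$$

Put $\xi(\zeta)=\sum_{k\ge2}a_k^2$ and $Z_x=\int_{B_x}e^{\beta H}d\nu$. The mean of $Z_x$ for the field $H^{x,u}$ is

$$\bar Z(u)=\int_{B_x}\exp N\big(\beta uq^p+\tfrac12\beta^2\xi\big)\,d\nu.$$

The function $\frac12\log\zeta+\beta E_0q^p+\frac12\beta^2\xi$ has second derivative at most $-1/(2\zeta^2)+C\ell<0$ on $(0,z_*]$. Let $\bar z$ be its unique maximizer there, and put

$$\bar q=\sqrt{1-\bar z/p},\qquad \bar e=E_0\bar q^{\,p}+\beta\xi(\bar z).$$

LEMMA 5.3. *W.h.p. the following hold.*

(a) *All points of $\mathcal N$ are regular, and $|\mathcal N|\le e^{C_pN^{0.92}}$.*

(b) *$\sum_{x\in\mathcal N}\pi(B_x)\ge1-o(1)$ and $|\log(Z/\bar Z(E_0))|\le N^{0.93}$. Also $\bar Z(E_0)=p^{(\kappa-1/2+o_p(1))N}$.*

(c) *For each fixed $\eta>0$ there is $c'>0$ such that*

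$$\sum_{x\in\mathcal N}\pi\big(\sigma\in B_x:\ |\zeta-\bar z|+|H/N-\bar e|>\eta\big)+\sum_{x\in\mathcal N}\pi^{\otimes2}\big(\sigma,\sigma'\in B_x:\ |\tau\cdot\tau'|>\eta\big)\le e^{-c'N}.$$

PROOF. Work on the event (5.3). Let $\mathcal C$ be the set of critical points of height at least $Nu_A$, where $u_A=E_0-A/\sqrt\ell$. By Lemma 5.1 and (5.2), the mean number of nonregular points of $\mathcal C$ is at most $e^{(2A-K_0^2/4)N+o(N)}$. We choose $K_0$ so that this tends to zero. The same lemma bounds $|\mathcal N|$, which proves (a).

Integrate over the cap $C_x(1/\ell)$ around the global maximum. By (5.4),

$$Z\ge\exp N\big(\beta E_0-\tfrac12(\ell+\log\ell)-2\kappa\big).$$

On the other hand, since $u_A\le\beta$,

$$\mathbb E\,\nu(e^{\beta H};H\le Nu_A)\le\exp N\big(\beta u_A-\tfrac12u_A^2\big)\le\exp N\big(\beta E_0-\tfrac12E_0^2-\tfrac12(\kappa-1)A\big).$$

By (5.2), we can choose $A$, independently of $K_0$ and $L$, so that $\pi(H\le Nu_A)\to0$.

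Each connected component of $\{H\ge Nu_A\}$ has its maximum at some $x\in\mathcal C$. By (5.4), $H<Nu_A$ on the boundary of $B_x$. So the component lies in $B_x$, and the disjoint caps $B_x$, $x\in\mathcal C$, carry mass $1-o(1)$.

For $\sigma,\sigma'\in B_x$, the covariance of $W_x(\sigma)$ and $W_x(\sigma')$ is at most $Nz_*^2(\tau\cdot\tau')^2$. Moreover $\beta^2z_*^2\le1/8$. Hence, for the field $H^{x,u}$,

$$\mathbb EZ_x^2\le\bar Z(u)^2\iint e^{N(\tau\cdot\tau')^2/8}\,d\tau\,d\tau'\le C\bar Z(u)^2.\tag{5.5}$$

The variable $\log Z_x$ is $\sqrt N$-Lipschitz in the underlying Gaussians. The Paley–Zygmund inequality and concentration give

$$\mathbb P\big(Z_x\le\bar Z(u)e^{-N^{0.91}}\big)\le e^{-cN^{0.82}}.$$

By Lemma 5.1, w.h.p. this event occurs at no critical point of height at least $NE_0-\sqrt N$. Thus $Z\ge\bar Z(E_0)e^{-2N^{0.91}}$.

Next apply Lemma 5.1 to $F=Z_x\mathbf 1\{x\text{ is regular},\ u_A\le H(x)/N\le E_0\}$, which is at most $e^{\beta NE_0}$. For $t\ge0$,

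$$e^{N\Theta(E_0-t)}\bar Z(E_0-t)\le\bar Z(E_0)e^{-Nt(\beta(1-z_*)-E_0)}\le\bar Z(E_0)e^{-cNt}.$$

So the points of $\mathcal C\setminus\mathcal N$ contribute at most $\bar Z(E_0)e^{-cN^{0.92}}$ to $Z$, and those of $\mathcal N$ at most $\bar Z(E_0)e^{2N^{0.8}}$. The estimate of $\bar Z(E_0)$ is immediate from its definition. This proves (b).

For (c), consider the field $H^{x,u}$ with $0\le E_0-u\le N^{-0.08}$. After weighting by $e^{\beta H(\sigma)}$, the variable $H(\sigma)$ is Gaussian with mean $N(uq^p+\beta\xi)$ and variance at most $N$. By Laplace's method, the mean unnormalized mass of the first set in (c) is exponentially small compared with $\bar Z(E_0)$. By the integral in (5.5), that of the second is exponentially small compared with $\bar Z(E_0)^2$. Now use Lemma 5.1, Markov's inequality and (b). $\square$

## 6. Computation of capacities.

For any $\sigma\in S$, put $B_\sigma=C_\sigma(z_*)$ and $f_\sigma=\nu(f\mid B_\sigma)$. Let $w(\sigma)=\min\{Q(f):f_\sigma=1\}$, and let $\varphi_\sigma$ be the minimizer. Then

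$$Q(\varphi_\sigma,f)=w(\sigma)f_\sigma\quad\text{for all }f,\tag{6.1}$$

and $w(\sigma)^{-1/2}$ is the norm of $f\mapsto f_\sigma$ with respect to $Q^{1/2}$.

Let $U_x=\{L\le\zeta_x\le L+1\}$, taken in both hemispheres. Let $\chi$ be a function of $\zeta_x$, with values in $[0,1]$, which vanishes for $\zeta_x\le L$ and equals one for $\zeta_x\ge L+1$. We may assume $|\nabla\chi|\le C_p$.

6.1. *One well.*

LEMMA 6.1. *Let $x$ be as in Lemma 5.2, and let $\sigma\in B_x$. For all $f$:*

(a) *$\nu((f-f_x)^2\mid B_\sigma)\le p^{-N/3}\mathcal E(f)$, and $\int_{B_x}(f-f_x)^2e^{\beta H}d\nu\le e^{CN}\int_{B_x}|\nabla f|^2e^{\beta H}d\nu$.*

(b) *$p^{-(1/2+o_p(1))N}\le w(x)\le p^{-(1/2-2\kappa e^{-L/2})N}$, and $w(\sigma)=(1+o(1))w(x)$.*

(c) *$\int_{U_x\cap\{q>0\}}(f-f_x)^2e^{\beta H}d\nu\le CN^{-2}\mathcal E(f)$.*

PROOF. (a) A cap is geodesically convex and the sphere has Ricci curvature $N-2$. So the uniform measure on a cap satisfies the Poincaré inequality with constant one.

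Apply this to $C_x(4z_*)$, which contains $B_x$ and $B_\sigma$. On this cap $e^{\beta H}\ge p^{(\kappa-o_p(1))N}$, while $\nu(B_x)=p^{-(1/2+o_p(1))N}$. This proves the first bound. For the second, apply the inequality to $B_x$, where the oscillation of $\beta H$ is at most $CN$ by (5.4).

(b) The upper bound follows from Lemma 5.2, with the test function $(1-\chi)\mathbf 1\{q>0\}$.

For the lower bound, let $\theta$ be the angle from $x$, and let $O=B_x\setminus C_x(z_*/2)$. This annulus has at least half the volume of $B_x$. Take a direction $\tau$ as in the definition of regularity, an angle $\theta_0$ belonging to $O$, and $\theta_1\in[\pi/4,\pi/2]$. Then

$$f(\theta_0,\tau)^2\le2f(\theta_1,\tau)^2+4\int_{\theta_0}^{\pi/2}(\partial_\theta f)^2d\theta.$$

On the range of integration, $e^{\beta H}\sin^{N-2}\theta\ge p^{-(1/2+o_p(1))N}$. Average over $\theta_0$, $\theta_1$ and $\tau$, with the laws induced by $\nu$. The mean of $f^2$ over a subset of $B_x$ with at least a quarter of its volume is then at most

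$$C\nu(f^2)+p^{(1/2+o_p(1))N}\mathcal E(f).$$

With (a) and $1/\lambda\le p^{N/2}$, this gives $f_x^2\le p^{(1/2+o_p(1))N}Q(f)$. The last assertion of (b) holds because $|f_\sigma-f_x|\le p^{-N/6}Q(f)^{1/2}$ and $w(x)\le1$.

(c) Fix $\tau$, and let $\mu(\zeta)=e^{\beta H}\zeta^{(N-3)/2}(1-\zeta/p)^{-1/2}$. Since $z_*\ge8/\ell$, Lemma 5.2 gives $\mu'\le-N\mu$ on $[z_*/2,2L]$. Let $\zeta_0\in[z_*/2,z_*]$ and $g=f(\cdot,\tau)-f(\zeta_0,\tau)$. Integration by parts on $[\zeta_0,L+1]$ gives $N\int g^2\mu\le2\int gg'\mu$, and hence

$$\int g^2\mu\le4N^{-2}\int(g')^2\mu.$$

Here $|g'|\le|\nabla f|$, because $|\nabla\zeta|^2=4p\zeta q^2\ge1$. Integrating over $\tau$ bounds the contribution of $g$.

It remains to treat $f(\zeta_0,\tau)-f_x$. Average $\zeta_0$ over $O$ and use (a). The contribution is at most $2\nu(U_x)\max_{U_x}e^{\beta H}\,p^{-N/3}\mathcal E(f)$, which is exponentially small compared with $\mathcal E(f)$. $\square$

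The next lemma shows that the grounding term in $Q$ is harmless. It is the reason why $\nu$ acts as a single state.

LEMMA 6.2. *W.h.p., every $f$ with $|f|\le1$ satisfies*

$$\lambda\operatorname{Var}_\nu(f)\le p^{-N/5}\mathcal E(f)+p^{-(1/2+\delta)N}.$$

PROOF. Let $h=\sqrt\ell/(4\kappa)$. Call a great circle bad if $H<-hN$ somewhere on it. A given circle is bad with probability at most $e^{-(1-o(1))Nh^2/2}$. So w.h.p. the fraction of bad circles is at most $e^{-Nh^2/4}\le p^{-3\delta N}$.

Let $\sigma,\sigma'$ be independent and uniform, and let $\Gamma$ be the great circle through them. If $\Gamma$ is not bad, then

$$(f(\sigma)-f(\sigma'))^2\le Ce^{\beta hN}\int_\Gamma|\nabla f|^2e^{\beta H}.$$

The average over $\Gamma$ of arc length is a constant multiple of $\nu$, and $e^{\beta hN}=p^{N/4}$. Therefore $\operatorname{Var}_\nu(f)\le Cp^{N/4}\mathcal E(f)+2p^{-3\delta N}$. Multiply by $\lambda$. $\square$

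6.2. *Two wells.* The following is the main estimate of the paper.

PROPOSITION 6.3. *W.h.p., all distinct $x,y\in\mathcal N$ satisfy*

$$|x\cdot y|\le2N^{-0.02},\qquad |Q(\varphi_x,\varphi_y)|\le C_pN^{-1}\sqrt{w(x)w(y)}.$$

PROOF. We use Lemma 5.1. Let $x$ be uniform and independent of $H$, let $u\in[E_0-N^{-0.08},E_0]$, and put $H'=H^{x,u}=H+D$. Primes on $Q,\mathcal E,w,\varphi$ refer to $H'$.

We shall define an event of probability at least $1-e^{-N^{0.95}}$ with the following property. If $x$ is regular, and $y\ne x$ is a regular critical point of $H'$ with height in $[NE_0-N^{0.92},NE_0]$, then both conclusions hold for $H'$. This suffices by (5.3) and Lemma 5.3(a), since $e^{N\Theta(u)}\le e^{C_pN^{0.92}}$.

*Step 1: the size of $D$.* Outside an event of probability $e^{-cN}$, we have $|H(x)|\le N$, $|\nabla H(x)|\le2N\sqrt p$ and $\max H\le N(E_0+1)$. Then (5.1) gives $|D|\le2N(\sqrt\ell+\sqrt\zeta)|q|^{p-1}$. Since $|q|^{p-3}\le e^{-\zeta/3}$, we obtain

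$$|D|\le3\sqrt p\,N|q|^{p-1},\qquad |D|\le C_0\sqrt\ell\,Nq^2e^{-\zeta/4},\tag{6.2}$$

with $C_0$ an absolute constant. By Lemma 5.2 and (6.2), for $L$ large,

$$e^{\beta H},\ e^{\beta H'}\le p^{\delta N/4}\quad\text{on }U_x.\tag{6.3}$$

Let $\Lambda(q)=-\frac12\log(1-q^2)\ge q^2/2$. We claim that

$$\beta|D(\sigma)|\le\tfrac12N\Lambda(x\cdot\sigma')\tag{6.4}$$

whenever $\zeta_x(\sigma)\ge L$, $\zeta_x(\sigma')\le2\zeta_x(\sigma)$ and $|x\cdot\sigma'|\ge|x\cdot\sigma|/2$. If $\zeta_x(\sigma)\le\sqrt p$, then $\Lambda(x\cdot\sigma')\ge\ell/5$, and (6.4) follows from (6.2) for $L$ large. Otherwise $\Lambda(x\cdot\sigma')\ge(x\cdot\sigma)^2/8$, and it follows from (6.2) for $p$ large.

*Step 2: $y$ is close to a critical point of $H$.* Call a critical point $v$ of $H$ *exceptional* if $|x\cdot v|>N^{-0.02}$ and

$$H(v)/N\ge\max\big\{E_0/2,\ E_0-N^{-0.08}-\Lambda(x\cdot v)/(2\beta)\big\}.$$

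If $H(v)=Nu'$, this requires

$$\Lambda(x\cdot v)\ge t:=\max\{2\beta(E_0-u'-N^{-0.08}),\ N^{-0.04}/2\}.$$

The probability of this over $x$ is at most $C\sqrt Ne^{-(N-3)t}$. By (5.2), $\Theta(u')\le t/2+\beta N^{-0.08}$. Lemma 5.1, applied to $H$, shows that there is no exceptional point outside an event of probability $e^{-cN^{0.96}}$.

Now let $y$ be as above, and put $r=|x\cdot y|$. By Lemma 5.2, $\zeta_x(y)\ge2L$. Let $v$ maximize $H$ on $C_y(1)$, and put $d=|v-y|\le2/\sqrt p$. On this cap $\zeta_x\ge L$, so $|D|\le N\sqrt\ell/10$. By (5.4) for $H'$, and because $H(v)\ge H(y)$,

$$\tfrac14N\sqrt\ell\,\zeta_y(v)\le H'(y)-H'(v)\le D(y)-D(v).$$

Thus $\zeta_y(v)<1$, and $v$ is a critical point of $H$. The same inequality and (6.2) give $d^2\le6\sqrt p\,(r+d)^{p-1}$. As $d\le2/\sqrt p$, this forces $d\le r/2$.

Hence (6.4) applies with $\sigma=y$ and $\sigma'=v$. Since $H(v)\ge H'(y)-|D(y)|$, the point $v$ satisfies the height condition for being exceptional. Therefore $|x\cdot v|\le N^{-0.02}$. It follows that

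$$r\le2N^{-0.02},\qquad v\in B_y,\qquad H(v)\ge NE_0-2N^{0.92}.\tag{6.5}$$

*Step 3: the potential of $v$ does not see $x$.* For any critical point $v$ of $H$ with $H(v)\ge NE_0-2N^{0.92}$, write $\varphi=\varphi_v$ and $w=w(v)$. These depend on $H$ only. Define

$$\mathcal R=\int_{|q|>N^{-0.02}}(1-q^2)^{-N/4}|\nabla\varphi|^2e^{\beta H}d\nu+p^{\delta N/4}\int_{U_x}\big(\varphi^2+\lambda^{-1}|\nabla\varphi|^2e^{\beta H}\big)d\nu.$$

Average over $x$. For fixed $\sigma$, the overlap $q$ has density at most $C\sqrt N(1-q^2)^{(N-3)/2}$. Also $Q(\varphi)=w$ and $\nu(U_x)/\lambda=p^{-(\delta-o_p(1))N}$. So the average of $\mathcal R$ is at most $e^{-cN^{0.96}}w$.

By Lemma 5.1, the mean number of such $v$ is at most $e^{C_pN^{0.92}}$. Outside an event of probability $e^{-cN^{0.96}}$, all of them therefore satisfy

$$\mathcal R\le N^{-2}w.\tag{6.6}$$

This completes the definition of our event.

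*Step 4: comparison of the two forms.* Take $v$ from Step 2. As $\chi=1$ on $B_v$, (6.1) gives $wf_v=Q(\varphi,\chi f)$. Hence

$$Q'(\chi\varphi,f)-wf_v=\int\chi\nabla\varphi\cdot\nabla f\,(e^{\beta H'}-e^{\beta H})d\nu+\int\varphi\nabla\chi\cdot\nabla f\,e^{\beta H'}d\nu-\int f\nabla\varphi\cdot\nabla\chi\,e^{\beta H}d\nu.$$

By the Cauchy–Schwarz inequality, the square of the first term is at most

$$\mathcal E'(f)\int\chi^2\,4\sinh^2(\beta D/2)\,|\nabla\varphi|^2e^{\beta H}d\nu.$$

Where $|q|\le N^{-0.02}$, (6.2) gives $4\sinh^2(\beta D/2)\le N^{-2}$. Elsewhere on the support of $\chi$, (6.4) with $\sigma'=\sigma$ bounds it by $(1-q^2)^{-N/4}$. So the square of the first term is at most $\mathcal E'(f)(N^{-2}w+\mathcal R)$.

By (6.3), the squares of the second and third terms are at most $C_p\mathcal E'(f)\mathcal R$ and $C_p\lambda\nu(f^2)\mathcal R$. With (6.6),

$$|Q'(\chi\varphi,f)-wf_v|\le C_pN^{-1}\sqrt{w\,Q'(f)}\quad\text{for all }f.\tag{6.7}$$

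Taking $f=\chi\varphi$ gives $Q'(\chi\varphi)\le2w$, and so $w'(v)\le2w$. By (6.5) and Lemma 6.1(b), $w'(y)\le3w$.

Next take $f=\varphi'_x$. Since $\chi\varphi$ vanishes on $B_x$, (6.1) gives $Q'(\chi\varphi,\varphi'_x)=0$. Thus

$$|(\varphi'_x)_v|\le C_pN^{-1}\sqrt{w'(x)/w'(y)}.$$

By Lemma 6.1(a), replacing $v$ by $y$ on the left costs at most $p^{-N/6}\sqrt{w'(x)}$. Finally $Q'(\varphi'_x,\varphi'_y)=w'(y)(\varphi'_x)_y$, and $w'(y)\le1$. This gives the second conclusion, and the first is in (6.5). $\square$

We also need that little energy is dissipated inside the wells.

LEMMA 6.4. *W.h.p., uniformly over $x,y\in\mathcal N$ and $\sigma\in B_y$,*

$$\int_{\zeta_x\le L}|\nabla\varphi_\sigma|^2e^{\beta H}d\nu=o(w(\sigma)).$$

PROOF. Write $w=w(\sigma)$, and let $g$ be $\varphi_\sigma$ truncated to $[-1,1]$. Then $Q(g)\le w$, and $g_\sigma=1-o(1)$ by Lemma 6.1(a). Let $m=g_x$ on $\{q>0\}$ and $m=0$ on $\{q<0\}$, the latter case arising only for odd $p$. Put $\tilde g=m+\chi(g-m)$.

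We have $\int(g-m)^2|\nabla\chi|^2e^{\beta H}d\nu=o(w)$. On $\{q>0\}$ this is Lemma 6.1(c). On $U_x\cap\{q<0\}$, Lemma 5.2 and the oddness of $H$ give $e^{\beta H}\le p^{-cN}$, while $\nu(U_x)\le p^{o_p(1)N}w$. Also $\lambda\nu(\zeta_x\le L+1)=o(w)$. Hence $Q(\tilde g)\le(1+o(1))w$.

Moreover $\tilde g_\sigma=1-o(1)$. For $y=x$ this follows from Lemma 6.1(a). For $y\ne x$, Proposition 6.3 gives $\chi=1$ on $B_\sigma$. By (6.1),

$$Q(\tilde g-\varphi_\sigma)=Q(\tilde g)-2w\tilde g_\sigma+w=o(w).$$

Since $\nabla\tilde g=0$ on $\{\zeta_x\le L\}$, the lemma follows. $\square$

**7. Proofs of the main results.** Let $\langle\cdot\rangle$ denote the average over independent samples $\sigma^1,\sigma^2,\dots$ from $\pi$. Put $\varrho_{ab}=(\sigma^a\cdot\sigma^b)^p$, and write $a\sim b$ if $\varrho_{ab}>1/2$. We first show that, in probability under $\mathbb E\langle\cdot\rangle$,

$$\varrho_{12}-\bar q^{\,2p}\,\mathbf 1\{\sigma^1,\sigma^2\text{ lie in the same pure state}\}\to0.\tag{7.1}$$

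Within one pure state this is Lemma 5.3(c).

For two different states, fix $\eta$ and take $c'$ from that lemma. The states of mass below $e^{-c'N/4}$ have vanishing total mass, by Lemma 5.3(a). In each of the others, the mean of $(\tau\cdot\tau')^2$ under $\pi_j^{\otimes2}$ is at most $2\eta^2$. By the Cauchy–Schwarz inequality, every unit vector $v$ then satisfies

$$\pi_j\big((\tau\cdot v)^2\big)\le\big[\pi_j^{\otimes2}\big((\tau\cdot\tau')^2\big)\big]^{1/2}\le2\eta.$$

The centers are asymptotically orthogonal by Proposition 6.3, so (7.1) follows. As $\bar q^{\,2p}=1-o_p(1)$, the relation $\sim$ asymptotically means lying in the same pure state.

Next we integrate by parts in the manner of Ghirlanda and Guerra [20], but we allow the test function to depend on $H$. Let $f=f(\sigma^1,\dots,\sigma^n;H)$ be bounded. Let $\partial f$ be its derivative when $H$ is perturbed in the direction of the function $\sigma\mapsto(\sigma^1\cdot\sigma)^p$, and assume $\partial f$ is bounded. Then

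$$N^{-1}\mathbb E\langle H(\sigma^1)f\rangle=\mathbb E\Big\langle\beta f\Big(\sum_{l\le n}\varrho_{1l}-n\varrho_{1,n+1}\Big)+\partial f\Big\rangle.$$

By Lemma 5.3(c), $H(\sigma^1)/N\to\bar e$. The convergence holds in $L^1$, because $N^{-1}\max|H|$ is bounded in $L^2$. Put $n_1=\#\{l\le n:l\sim1\}$ and

$$\alpha=1-\frac{1-\bar e/\beta}{\bar q^{\,2p}}=\frac1\kappa+o_p(1).$$

Using (7.1), we obtain

$$n\,\mathbb E\langle f\,\mathbf 1\{n+1\sim1\}\rangle=\mathbb E\langle(n_1-\alpha)f\rangle+\frac{\mathbb E\langle\partial f\rangle}{\beta\bar q^{\,2p}}+o(1).\tag{7.2}$$

PROOF OF THEOREM 4.2. (a) Take $f$ to depend only on the relation $\sim$, so that $\partial f=0$. By (7.2) and symmetry, the next sample joins a given class of size $n_1$ with limiting probability $(n_1-\alpha)/n$. The partitions therefore converge to the Chinese restaurant process with parameters $(\alpha,0)$. By Kingman's correspondence [23, Chapters 2 and 3], the ranked masses converge to $PD(\alpha,0)$. The limit has total mass one, so the convergence is in $\ell^1$.

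(b) Let $n=m+r$. For $l>m$, let $N_l$ be the number of $l'\in(m,n]$ with $l'\sim l$. Define

$$f_{m,r}=\mathbf 1\{\text{for }l\le n:\ l\sim1\iff l\le m\}\,\frac{w(\sigma^1)}{w(\sigma^1)+\sum_{l>m}w(\sigma^l)/N_l},\qquad F(m,r)=\mathbb E\langle f_{m,r}\rangle.$$

By Lemma 6.1(b), the fraction is asymptotically the share of the state of $\sigma^1$ in the total capacity of the sampled states. These shares sum to one, so symmetry gives $F(1,r)\le1/(r+1)+o(1)$.

Differentiating the minimum that defines $w(\sigma)$ gives

$$\partial\log w(\sigma)=\frac\beta{w(\sigma)}\int(\sigma^1\cdot\sigma')^p\,|\nabla\varphi_\sigma(\sigma')|^2e^{\beta H(\sigma')}d\nu(\sigma').$$

This is always at most $\beta$ in absolute value. If $\sigma^1\in B_x$ and $\zeta_x(\sigma')\ge L$, then $|\sigma^1\cdot\sigma'|^p\le e^{-L/4}$. By Lemma 6.4,

$$\mathbb E\langle|\partial f_{m,r}|\rangle\le2\beta e^{-L/4}F(m,r)+o(1).$$

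For $L$ large, (7.2) now yields

$$F(m+1,r)\le\frac{m-\alpha/2}{m+r}\,F(m,r)+o(1).$$

Let $s_n=\sum_{m=1}^n\binom{n-1}{m-1}F(m,n-m)$. Up to $o(1)$, this is the mean share of the state of $\sigma^1$ among the states of $n$ samples. Iterating the last inequality,

$$\limsup_Ns_n\le\sum_{m=1}^n\frac1{n-m+1}\prod_{j=1}^{m-1}\Big(1-\frac\alpha{2j}\Big)\le\sum_{m=1}^n\frac{m^{-\alpha/2}}{n-m+1}.$$

The right-hand side tends to zero as $n\to\infty$. On the other hand, consider the event that $\sigma^1\in B_i$ and all $n$ samples lie in the first $k$ states. It shows that

$$\mathbb E\Big[\frac{\gamma_iw_i}{\sum_{j\le k}w_j}\Big]\le s_n+n\,\mathbb E\Big[1-\sum_{j\le k}\gamma_j\Big]+o(1).$$

Let $N$, then $k$, then $n$ tend to infinity. By (a), $\gamma_i$ is bounded away from zero in probability. Since $w_j/w_i=T_i/T_j$, this proves (b).

(c) A change of $H$ by $t$ in the supremum norm changes $\log w(x)$ by at most $\beta t$. Let $m_N$ be the mean of $\log w(x)$ for the field $H^{x,E_0}$. For $H^{x,u}$ with $|u-E_0|\le N^{-0.08}$, Gaussian concentration gives

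$$\mathbb P\big(|\log w(x)-m_N|>N^{0.97}\big)\le e^{-c_pN^{0.94}}.$$

By Lemma 5.1, w.h.p. no $x\in\mathcal N$ has such a deviation. Take $t_N=\bar Z(E_0)e^{-m_N}$ and use Lemma 5.3(b).

The bounds on $t_N$ follow from Lemmas 5.3(b) and 6.1(b). Here we use that $L$ may be taken arbitrarily large as $p\to\infty$, since it does not enter the definition of $T_j$. $\square$

PROOF OF THEOREM 4.1. We check that (A1)–(A4) hold w.h.p., for some $\eta\to0$, with $k=\min(M,\lfloor\sqrt N\rfloor)$ and $T_0=p^{N/2}$.

Condition (A1) follows from Theorem 4.2(a), and (A2) from the second bound in Lemma 6.1(a).

Let $x_j$ be the center of $B_j$, and put $e_j=\varphi_{x_j}/\sqrt{w_j}$. By (6.1), $Q(e_j,g)=\sqrt{w_j}\,g_j$. By Proposition 6.3, the Gram matrix of $e_1,\dots,e_k$ for $Q$ is within $C_pN^{-1/2}$ of the identity in operator norm. This has two consequences.

First, any values $b_j$ are attained by a combination $f$ of the $e_j$ with

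$$\mathcal E(f)\le Q(f)\le(1+o(1))\sum_{j\le k}w_jb_j^2.$$

Dividing by $Z$ gives (A4).

Second, $\sum_{j\le k}w_jg_j^2\le(1+o(1))Q(g)$ for every $g$. Take $g=f-\nu(f)$ with $|f|\le1$. By Lemma 6.2,

$$\sum_{j\le k}w_j(f_j-\nu(f))^2\le(1+o(1))\mathcal E(f)+2p^{-(1/2+\delta)N}.$$

The last term is $o(\min_jw_j)$ by Lemma 6.1(b). Dividing by $Z$ gives (A3).

By Theorem 4.2, $\gamma_i$ is bounded away from zero in probability, and $\varepsilon T_i\ge T_0$ w.h.p. Theorem 3.1 completes the proof. $\square$
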